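# A disproof of Graham's conjecture on van der Waerden numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-colour van der Waerden number satisfies $W(k;2)>2^{k^{c\log k}}$ for an absolute constant $c>0$ and all large $k$. The best previous lower bound was $k^{ck}$, and Graham conjectured the upper bound $2^{k^2}$. Our result gives a two-colouring of $\{1,\dots,N\}$ whose longest monochromatic arithmetic progression has length $(\log N)^{o(1)}$, whereas a random colouring gives about $2\log_2N$. The proof is elementary and self-contained.

## 1. Introduction

All logarithms are to base 2, and $[N]=\{1,\dots,N\}$. A *$k$-AP* is a progression $a,a+d,\dots,a+(k-1)d$ with $d\ne0$. The van der Waerden number $W(k;r)$ is the least $N$ such that every $r$-colouring of $[N]$ contains a monochromatic $k$-AP.

Benjamini, Yadin and Zeitouni [3] showed that the longest progression in a uniformly random subset of $[N]$, or of $\mathbb Z/N\mathbb Z$, has length $(2+o(1))\log N$ with high probability. The extremal counterpart asks how much better than random a two-colouring can be. This is the problem of the growth of $W(k;2)$.

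### Previous results

Until 2026, all lower bounds for a fixed number of colours were exponential in $k$. These include the bounds of Erdős and Rado [7], Berlekamp [5], and Kozik and Shabanov [12]. The recent advances are as follows.

- Fox and Hunter [8] proved $W(k;3)>2^{k(\log^*k)/4}$ for large $k$. They also proved $W(k;r)\ge r^{(1-\varepsilon)k\ln k}$ for $k\ge k_0(\varepsilon)$ and $r\ge(\ln k)^{3/\varepsilon}$.
- Campos, Fox and Schildkraut [6] proved $W(k;2)\ge(1-o(1))k2^{k-1}$.
- OpenAI [13] proved $W(k;r)>k^{ck\lfloor\log r\rfloor}$ with $c=10^{-5}$, for large $k$ and all $r\ge2$. This answered Erdős's question whether $W(k;2)^{1/k}\to\infty$.

Each of these lower bounds has logarithm $O(k\log k\log r)$. For two colours, the best of them improves on the progression length in a random colouring by a factor of order $\log\log N$.

In the other direction, Gowers [9] proved $W(k;r)\le2^{2^{r^{2^{2^{k+9}}}}}$. Graham conjectured that $W(k;2)\le2^{k^2}$, and offered 1000 dollars for a resolution [10].

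### New results

**Theorem 1.** *There is an absolute constant $k_0$ such that, for all $k\ge k_0$ and all $r\ge2$,*
$$\log W(k;r)>(k\log r)^{(\log k)/150}.$$
*In particular,*
$$W(k;2)>2^{k^{(\log k)/150}}.$$

Thus Graham's conjecture is false, and it remains false if $k^2$ is replaced by any polynomial in $k$. In a range of the same shape, we can make every progression nearly balanced.

**Theorem 2.** *Fix $0<\eta<1$, and let $k$ be sufficiently large in terms of $\eta$. Suppose that $2\le r\le k^{1-\eta}$, $N\ge k$, and $\log N\le k^{\eta^2(\log k)/150}$. Then there is a colouring $\chi:[N]\to[r]$ such that, for every $k$-AP $P$ and every colour $i$,*
$$\Big|\,\#\{x\in P:\chi(x)=i\}-\frac kr\,\Big|<\sqrt{\frac{k^{1+\eta}}r}.$$
*In particular, every $k$-AP contains all $r$ colours. If $N$ is prime, the same holds in $\mathbb Z/N\mathbb Z$.*

**Corollary 3.**

*(a) There is a single two-colouring of $\mathbb N$ such that, for all large $N$, every monochromatic progression in $[N]$ has length at most $2^{13\sqrt{\log\log N}}$.*

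*(b) For $\eta,k,N$ as in Theorem 2, some subset of $[N]$ of density at least $1-1/\lfloor k^{1-\eta}\rfloor$ contains no $k$-AP.*

*(c) Let $H(k)$ be the least $N$ such that every colouring of $[N]$ contains a monochromatic or rainbow $k$-AP. Then $H(k)>2^{k^{(\log k)/150}}$ for large $k$.*

For comparison with (b), any set without a $k$-AP omits at least $\lfloor N/k\rfloor$ points of $[N]$. Fox and Hunter [8] noted as a bottleneck that, for $r\le k^{O(1)}$, they knew no such set of density even $1/r$ in an interval of length $r^{(1+\Omega(1))k\ln k}$. Part (c) improves their bound $H(k)\ge k^{(1-o(1))k\ln k}$.

For fixed $k$ and $r\to\infty$, Rankin's construction [14] gives $\log W(k;r)\ge c_k(\log r)^{\lceil\log k\rceil}$; see [8]. That is stronger than Theorem 1 in this regime. Theorem 1 attains an exponent of the same order, $\log k$, for every $r\ge2$. We have not optimised the constant $1/150$.

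### The method

We first label the points and then colour the labels at random. The union bound then runs over the words of labels seen along progressions. Our labelling has far fewer words than there are progressions, yet no label is repeated often within a word.

**Theorem 4.** *There is an absolute constant $A$ with the following property. Let $k\ge2$ and $\tau\ge0$ be integers, let $R\ge32$ be a multiple of $4$, and put*
$$s=2^\tau,\qquad B=2^{R^{2\tau+1}}.$$
*There is a map $\Lambda$ from $\mathbb R/\mathbb Z$ to a finite set such that the words*
$$\omega(x,\delta)=\big(\Lambda(x+j\delta)\big)_{0\le j<k}\qquad(x,\delta\in\mathbb R)$$
*satisfy the following.*

*(i) There are at most $2^{AR^6s^8\log k}$ distinct words.*

*(ii) If $p$ is a prime with $k\le p<B$, and $d$ is an integer not divisible by $p$, then no label occurs more than $s+1$ times in $\omega(x,d/p)$.*

The exponent in (i) is a fixed polynomial in $R$, $s$ and $\log k$, while $\log B=R^{2\log s+1}$. For two colours we take $R$ and $s$ to be small powers of $k$.

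The labels come from nested roundings $v_a=\lceil zX_av_{a-1}\rceil$, where the $X_a$ are integer matrices. Before rounding, each step is linear in the preceding vector. This gives a bound on the number of words that does not depend on the entries of the matrices.

On the other hand, the constructions of Behrend [2] and Rankin [14] get their strength from taking sums of squares, repeatedly in Rankin's case. The main new idea, in Lemma 5 and Proposition 6, is that nested linear roundings can simulate this repeated squaring. Each extra squaring doubles the number of roundings but does not increase the dimension.

Several other ingredients have precedents. Colouring labels at random, and counting label words by hyperplane arrangements, are both used in [13]. Nested roundings describe orbits on nilmanifolds [4], although we need none of that theory. Adamczewski and Konieczny [1] proved polynomial word complexity for each fixed sequence of this kind. Lemma 7 is a quantitative relative of the connection between multiple recurrence and nil-Bohr sets in [11].

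**Notation.** For a vector $v$, we write $|v|$ for its supremum norm, and $|v|_1,|v|_2$ for its $\ell^1$ and Euclidean norms. For real $z$, we write $\|z\|$ for the distance to the nearest integer. Floors and ceilings act coordinatewise.

## 2. A small test for being very close to an integer

### 2.1 Chains

A *chain* of length $\ell\ge1$ is a sequence of *links*
$$\mathcal C=\big((\nu_1,\mu_1),\dots,(\nu_\ell,\mu_\ell)\big),\qquad \nu_a\in\mathbb Z^{n_{a-1}},\quad\mu_a\in\mathbb Z^{n_a},\quad n_0=1,$$
such that
$$\mu_a\cdot\nu_{a+1}=0\qquad(1\le a<\ell).\tag{1}$$
Its *matrices* are $X_a=\mu_a\nu_a^{\mathsf T}$. Thus $X_av=(\nu_a\cdot v)\mu_a$ and $X_{a+1}X_a=0$. Its *dimension* is $\max_an_a$. Its *height* and *weight* are
$$\operatorname{ht}(\mathcal C)=\max_a\max\{|\nu_a|_1,|\mu_a|_1\},\qquad \operatorname{wt}(\mathcal C)=\max_a\min\{|\nu_a|_1,|\mu_a|_1\}.$$

A real number $z$ *passes $\mathcal C$ with tolerance $\varepsilon$* if there are integer vectors $v_0=1,v_1,\dots,v_\ell$ such that
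$$|v_a-zX_av_{a-1}|\le\varepsilon\qquad(1\le a\le\ell).$$
For example, $z$ passes the one-link chain $\mathcal C_0=((1,1))$ with tolerance $\varepsilon$ exactly when $\|z\|\le\varepsilon$.

We use two operations on chains.

**Dilation.** Let $K$ be a positive integer. Form $K\mathcal C$ by multiplying by $K$, in each link, the vector of larger $\ell^1$ norm. In case of a tie, multiply $\mu_a$. Each matrix is multiplied by $K$, so $z$ passes $K\mathcal C$ if and only if $Kz$ passes $\mathcal C$ with the same tolerance. Also,
$$\operatorname{wt}(K\mathcal C)=\operatorname{wt}(\mathcal C),\qquad \operatorname{ht}(K\mathcal C)\le K\operatorname{ht}(\mathcal C).\tag{2}$$

**Subdivision.** Let $D$ be a positive integer. For $y\in\mathbb R^{D+2}$, define
$$q(y)=y_1^2+\dots+y_D^2-y_{D+1}y_{D+2},\qquad y^*=(2y_1,\dots,2y_D,-y_{D+2},-y_{D+1}).$$
Then
$$q(x+y)=q(x)+y^*\cdot x+q(y),\qquad y^*\cdot y=2q(y),\qquad |y^*|_1\le2|y|_1.$$
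Suppose $\theta\in\mathbb Z^{D+2}$ satisfies $q(\theta)=0$. Form $\mathcal C^\theta$ by replacing each link $(\nu_a,\mu_a)$ with the two links
$$(\nu_a,\theta),\quad(\theta^*,\mu_a).$$
Since $\theta\cdot\theta^*=0$, this is a chain. It has twice the length of $\mathcal C$, and
$$\operatorname{wt}(\mathcal C^\theta)\le\operatorname{ht}(\mathcal C),\qquad \operatorname{ht}(\mathcal C^\theta)\le\max\{\operatorname{ht}(\mathcal C),2|\theta|_1\}.\tag{3}$$

**Lemma 5 (subdivision simulates squaring).** *Let $0<\varepsilon<1/2$, and suppose that $z$ passes $\mathcal C^\theta$ with tolerance $\varepsilon$. Write $z\theta=m+y$ with $m\in\mathbb Z^{D+2}$, and suppose that*
$$\operatorname{wt}(\mathcal C)\,|y|_1\le\tfrac12.\tag{4}$$
*Then $q(y)$ passes $\mathcal C$ with tolerance $2\varepsilon$.*

*Proof.* Let $v_0=1,w_1,v_1,\dots,w_\ell,v_\ell$ be integer vectors witnessing that $z$ passes $\mathcal C^\theta$. Put $g_a=\nu_a\cdot v_{a-1}\in\mathbb Z$. Then
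$$w_a=zg_a\theta+e_a,\qquad v_a=z(\theta^*\cdot w_a)\mu_a+e_a',\qquad |e_a|,|e_a'|\le\varepsilon.\tag{5}$$
We have $g_1=\nu_1$. For $a>1$, equations (1) and (5) give $g_a=\nu_a\cdot e'_{a-1}$. Hence
$$|g_a|\le|\nu_a|_1\qquad\text{for all }a.\tag{6}$$

All congruences below are modulo 1. Since
$$0=q(z\theta)=q(m)+y^*\cdot m+q(y)$$
and $q(m)$ is an integer, we have $y^*\cdot m\equiv-q(y)$. Consider the integer vector
$$u_a=w_a-g_am=g_ay+e_a.$$
Using $z\theta^*=m^*+y^*$, we obtain
$$z(\theta^*\cdot w_a)\equiv y^*\cdot w_a\equiv y^*\cdot u_a-g_aq(y).\tag{7}$$

*Case 1: $|\nu_a|_1\le\operatorname{wt}(\mathcal C)$.* By (4) and (6), $|u_a|\le1/2+\varepsilon<1$. Hence $u_a=0$, and (7) becomes
$$z(\theta^*\cdot w_a)\equiv-g_aq(y).$$

*Case 2: $|\nu_a|_1>\operatorname{wt}(\mathcal C)$.* Then $|\mu_a|_1\le\operatorname{wt}(\mathcal C)$. Substituting $u_a=g_ay+e_a$ in (7) gives
$$z(\theta^*\cdot w_a)\equiv g_aq(y)+y^*\cdot e_a.$$
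By (4), the last term satisfies
$$|(y^*\cdot e_a)\mu_a|\le2|y|_1\,\varepsilon\operatorname{wt}(\mathcal C)\le\varepsilon.$$

In both cases, (5) shows that there are an integer $h_a$ and a sign $\sigma_a\in\{-1,1\}$ with
$$|v_a-h_a\mu_a-\sigma_aq(y)g_a\mu_a|\le2\varepsilon.\tag{8}$$
Define integer vectors $\tilde v_0=1$ and $\tilde v_a=\sigma_1\cdots\sigma_a(v_a-h_a\mu_a)$. By (1),
$$X_a\tilde v_{a-1}=\sigma_1\cdots\sigma_{a-1}\,g_a\mu_a.$$
Thus (8) says exactly that $|\tilde v_a-q(y)X_a\tilde v_{a-1}|\le2\varepsilon$. ∎

### 2.2 Iteration

Two issues arise when we iterate Lemma 5. First, $q$ is indefinite; we control its last two variables by a smaller test. Second, (4) requires $y$ to be small already. We obtain this by applying a nested sequence of tests, each of which supplies hypothesis (4) for the next.

**Proposition 6.** *Let $R\ge32$ be a multiple of $4$, and put*
$$D=4R^2,\qquad B_t=2^{R^{t+1}},\qquad\varepsilon_t=2^{-t-R^2}\qquad(t\ge0).$$
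*There are families of chains $\mathcal F_0\subseteq\mathcal F_1\subseteq\cdots$ such that the following hold for every $t$.*

*(a) $\mathcal F_t$ has at most $2^t$ chains, each of length at most $2^{t/2}$ and dimension at most $D+2$.*

*(b) Each chain in $\mathcal F_t$ has height at most $B_t^3$ and weight at most $B_t^{3/R^2}$.*

*(c) If a real number $z$ passes every chain in $\mathcal F_t$ with tolerance $\varepsilon_t$, then $\|z\|\le1/B_t$.*

*Proof.* Take $\mathcal F_0=\mathcal F_1=\{\mathcal C_0\}$. All three assertions hold for $t=0,1$.

Suppose that $\mathcal F_0,\dots,\mathcal F_{t+1}$ have been constructed. Let $L=B_t^{1/4}$. This is an integer with $L\ge256$ and $L^D=B_{t+2}$. Put
$$K=\sum_{i=0}^{D-1}L^{2i},\qquad\theta=(1,L,\dots,L^{D-1},1,K).$$
Then $q(\theta)=0$. Define
$$\mathcal F_{t+2}=\mathcal F_{t+1}\cup\{K\mathcal C:\mathcal C\in\mathcal F_t\}\cup\{\mathcal C^\theta:\mathcal C\in\mathcal F_t\}.$$

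*Proof of (a).* There are at most $2^{t+1}+2\cdot2^t=2^{t+2}$ chains. Their lengths are at most $2\cdot2^{t/2}$, and their dimensions are at most $D+2$.

*Proof of (b).* We have
$$K\le2|\theta|_1\le6K\le12L^{2D-2}\le B_{t+2}^2.$$
By (2) and (3), each new chain has height at most $B_{t+2}^2B_t^3\le B_{t+2}^3$. Its weight is at most $B_t^3=B_{t+2}^{3/R^2}$.

*Proof of (c).* Suppose that $z$ passes every chain in $\mathcal F_{t+2}$ with tolerance $\varepsilon_{t+2}$. Write $z\theta=m+y$, where $m$ is an integer vector and $|y|\le1/2$. The first link of $\mathcal C_0^\theta$ gives $|y|\le\varepsilon_{t+2}$. Consequently,
$$|y|_1\le(D+2)2^{-R^2}\le\tfrac12,\qquad |q(y)|\le|y|_1^2\le\tfrac14.\tag{9}$$
Both $z$ and $Kz$ pass every chain in $\mathcal F_t$ with tolerance $\varepsilon_t$. By (c) for $t$,
$$|y_{D+1}|=\|z\|\le1/B_t,\qquad |y_{D+2}|=\|Kz\|\le1/B_t.\tag{10}$$

We now prove, successively for $i=0,1,\dots,t$, that
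$$|y|_2^2\le4/B_i.\tag{11}$$

First we check (4) for every $\mathcal C\in\mathcal F_i$. For $i=0$ it follows from (9), since $\operatorname{wt}(\mathcal C_0)=1$. For $i\ge1$, part (b) gives $\operatorname{wt}(\mathcal C)\le B_{i-1}^{3/R}$. By Cauchy–Schwarz and (11) for $i-1$,
$$|y|_1\le2\sqrt{D+2}\,B_{i-1}^{-1/2}\le5R\,B_{i-1}^{-1/2}.$$
Since $B_{i-1}\ge2^R$ and $R\ge32$, it follows that
$$\operatorname{wt}(\mathcal C)|y|_1\le5R\,B_{i-1}^{3/R-1/2}\le5R\cdot2^{3-R/2}\le\tfrac12.$$

For each $\mathcal C\in\mathcal F_i\subseteq\mathcal F_t$, the chain $\mathcal C^\theta$ belongs to $\mathcal F_{t+2}$. Lemma 5 therefore shows that $q(y)$ passes every chain in $\mathcal F_i$ with tolerance $2\varepsilon_{t+2}\le\varepsilon_i$. By (9), and by (c) for $i$,
$$|q(y)|=\|q(y)\|\le1/B_i.$$
Together with (10), this gives
$$|y|_2^2=q(y)+y_{D+1}y_{D+2}+y_{D+1}^2+y_{D+2}^2\le\frac1{B_i}+\frac3{B_t^2}\le\frac4{B_i}.$$
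This proves (11).

Taking $i=t$ gives $|y|\le2L^{-2}$. For $1\le j<D$, the number $y_{j+1}-Ly_j$ is an integer, because $\theta_{j+1}=L\theta_j$. Its absolute value is at most $2(L+1)L^{-2}<1$, so it is zero. Therefore
$$\|z\|=|y_1|=L^{1-D}|y_D|\le2L^{-D-1}\le1/B_{t+2}.$$
This completes the induction. ∎

## 3. The labelling: proof of Theorem 4

Fix $k,\tau,R,s,B$ as in Theorem 4. Let $\mathcal F=\mathcal F_{2\tau}$ be the family from Proposition 6, and put
$$n=4R^2+2,\qquad\varepsilon=s^{-2}2^{-R^2},\qquad M=(s+2)k^{3s^3}/\varepsilon.$$
Note that $M$ is an integer. The family $\mathcal F$ has at most $s^2$ chains, each of length at most $s$ and dimension at most $n$. Any real number passing all of them with tolerance $\varepsilon$ is within $1/B$ of an integer.

For a chain in $\mathcal F$ with matrices $X_1,\dots,X_\ell$, and for $z\in\mathbb R$, define
$$v_0(z)=1,\qquad v_a(z)=\lceil zX_av_{a-1}(z)\rceil,$$
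and
$$f_a(z)=v_a(z)-zX_av_{a-1}(z)\in[0,1)^{n_a}.\tag{12}$$
The label $\Lambda(z)$ is the list of the vectors $\lfloor Mf_a(z)\rfloor$, over all chains in $\mathcal F$ and all their links. There are finitely many labels.

The map $\Lambda$ has period 1. Indeed, $X_av_{a-1}(z+1)=X_av_{a-1}(z)$ holds for $a=1$. Whenever it holds for $a$, we get
$$v_a(z+1)=v_a(z)+X_av_{a-1}(z),\qquad f_a(z+1)=f_a(z).$$
It then holds for $a+1$, because $X_{a+1}X_a=0$.

### 3.1 No label is repeated often

**Lemma 7.** *Suppose that $\Lambda(x+j\delta)$ is the same for all $j$ in a set $J\subseteq\{0,\dots,k-1\}$ of size $s+2$. Put*
$$Q=\prod_{i,j\in J,\ i<j}(j-i).$$
*Then $\|Q\delta\|\le1/B$.*

*Proof.* It suffices to show that $Q\delta$ passes each chain in $\mathcal F$ with tolerance $\varepsilon$. Fix such a chain, of length $\ell\le s$. For $j\in J$, write $V_a(j)=v_a(x+j\delta)$ and $F_a(j)=f_a(x+j\delta)$. By (12),
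$$V_a(j)-(x+j\delta)X_aV_{a-1}(j)=F_a(j).\tag{13}$$

For nonempty $I\subseteq J$ and a vector-valued function $G$ on $J$, consider the divided difference
$$\Delta_IG=\sum_{j\in I}\frac{G(j)}{\prod_{i\in I\setminus\{j\}}(j-i)}.$$
It is the coefficient of $T^{|I|-1}$ in the polynomial of degree less than $|I|$ that interpolates $G$ on $I$. Every denominator divides $Q$, so
$$Q\,\Delta_IV_a\text{ is an integer vector}.\tag{14}$$

The values of $F_a$ on $J$ lie in one cube of side $1/M$. If $|I|\ge2$, then $\Delta_I$ annihilates constants. Since $Q\le k^{\binom{s+2}2}\le k^{3s^2}$, we obtain
$$|\Delta_IF_a|\le\frac{s+2}M\le\varepsilon Q^{-s}<\frac1Q\qquad(|I|\ge2).\tag{15}$$

We claim that, for $0\le a\le\ell$, the function $V_a$ agrees on $J$ with a polynomial of degree at most $a$. This is clear for $a=0$. Assume it for $a-1$. Then $(x+j\delta)X_aV_{a-1}(j)$ agrees on $J$ with a polynomial of degree at most $a$. Hence (13) gives $\Delta_IV_a=\Delta_IF_a$ whenever $|I|=a+2$. By (14) and (15), all these divided differences are zero. The polynomial interpolating $V_a$ at any fixed $a+1$ points of $J$ therefore agrees with $V_a$ at every other point of $J$. This proves the claim.

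Let $\lambda_a$ be the coefficient of $T^a$ in that polynomial, so $\lambda_0=1$. For $a\ge1$, choose $I\subseteq J$ of size $a+1$. Then $\lambda_a=\Delta_IV_a$, so $Q\lambda_a$ is an integer vector. Applying $\Delta_I$ to (13) gives
$$|\lambda_a-\delta X_a\lambda_{a-1}|\le\varepsilon Q^{-s}.$$
The integer vectors $u_a=Q^a\lambda_a$ thus satisfy $u_0=1$ and
$$|u_a-Q\delta X_au_{a-1}|\le\varepsilon Q^{a-s}\le\varepsilon.$$
Hence $Q\delta$ passes the chain. ∎

This proves Theorem 4(ii). Indeed, suppose that a label occurs $s+2$ times when $\delta=d/p$. Every prime factor of $Q$ is less than $k\le p$, so $p\nmid Qd$. Hence $\|Q\delta\|\ge1/p>1/B$, contradicting Lemma 7.

### 3.2 There are few words

We use the standard fact that $h$ affine hyperplanes divide $\mathbb R^e$ into at most $\sum_{i\le e}\binom hi\le(h+1)^e$ open regions. It has the following consequence.

> $(*)$ If $\varphi_1,\dots,\varphi_h$ are affine functions on $\mathbb R^e$, then the vector $(\mathbf 1_{\varphi_i(\xi)\ge0})_{i\le h}$ takes at most $(h+1)^e$ values as $\xi$ varies.

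To deduce $(*)$, discard any constant functions and choose one point for each value of the vector. Add the same sufficiently small positive constant to every $\varphi_i$. The chosen points then lie in distinct open regions.

**Lemma 8.** *Put $U=(2nk)^s$. The number of distinct words $\omega(x,\delta)$ is at most $(4kMU)^{2n^2s^5}$.*

*Proof.* Fix a chain in $\mathcal F$, of length $\ell\le s$. We count the possibilities for its part of the word.

*Step 1: remove the integer parts of the coefficients.* Given $x$ and $\delta$, we define $n_a\times n_b$ matrices $\Gamma_{ab}(T)$ of integer polynomials, for $0\le b\le a\le\ell$. Let $\Gamma_{bb}$ be the identity. For $a>b$, obtain $\Gamma_{ab}(T)$ by rounding up every coefficient of every entry of $(x+T\delta)X_a\Gamma_{a-1,b}(T)$. Set
$$\Phi_{ab}(T)=\Gamma_{ab}(T)-(x+T\delta)X_a\Gamma_{a-1,b}(T)\qquad(a>b).$$
The entries of $\Gamma_{ab}$ and $\Phi_{ab}$ have degree at most $a-b$. All coefficients in $\Phi_{ab}$ lie in $[0,1)$.

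For $0\le j<k$, define integer vectors $c_0(j),\dots,c_\ell(j)$ successively by
$$v_a(x+j\delta)=\sum_{b=0}^a\Gamma_{ab}(j)c_b(j).$$
This is possible because $\Gamma_{aa}$ is the identity, and it gives $c_0(j)=1$. Substituting in (12), we find
$$f_a(x+j\delta)=c_a(j)+S_a(j),\qquad\text{where}\quad S_a(j)=\sum_{b<a}\Phi_{ab}(j)c_b(j).\tag{16}$$
The coordinates of $f_a$ lie in $[0,1)$, so $c_a(j)=-\lfloor S_a(j)\rfloor$. Moreover,
$$\lfloor MS_a(j)\rfloor=-Mc_a(j)+\lfloor Mf_a(x+j\delta)\rfloor.$$
By division with remainder, $\lfloor MS_a(j)\rfloor$ determines both $c_a(j)$ and $\lfloor Mf_a(x+j\delta)\rfloor$. It therefore suffices to count the possible arrays $(\lfloor MS_a(j)\rfloor)_{a,j}$.

*Step 2: bound the entries.* Each entry of $\Phi_{ab}(j)$ has absolute value at most $1+j+\dots+j^{a-b}\le k^{a-b}$. We show by induction that $|c_a(j)|\le(2nk)^a$. This holds for $a=0$. If it holds for all indices below $a$, then
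$$|S_a(j)|\le\sum_{b<a}nk^{a-b}(2nk)^b\le(2nk)^a.$$
The last bound is an integer, so it also bounds $|c_a(j)|$. In particular, $|S_a(j)|\le U$ for all $a,j$.

*Step 3: count.* Reveal the array in increasing order of $a$. Suppose its entries with index less than $a$ are fixed. Then all $c_b(j)$ with $b<a$ are fixed.

Consider one coordinate of $S_a(j)$. By (16), it equals $\psi_j(\xi)$, where $\psi_j$ is a fixed linear function and $\xi$ lists the coefficients in the corresponding row of $\Phi_{a0},\dots,\Phi_{a,a-1}$. The vector $\xi$ does not depend on $j$, and its dimension is at most
$$\sum_{b<a}n(a-b+1)\le2ns^2.$$
The $k$ integers $\lfloor M\psi_j(\xi)\rfloor$ are determined by the truth values of the inequalities
$$M\psi_j(\xi)\ge i\qquad(0\le j<k,\ i\in\mathbb Z,\ |i|\le MU).$$
There are $k(2MU+1)<4kMU$ inequalities. By $(*)$, these $k$ integers jointly have at most $(4kMU)^{2ns^2}$ possible values.

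A chain has at most $ns$ coordinates over all its links, and there are at most $s^2$ chains. Multiplying the bounds proves the lemma. ∎

Finally, $n\le5R^2$, and
$$\log(4kMU)=O(R^2+s^3\log k+s\log R)=O(R^2s^3\log k)$$
with absolute implied constants. By Lemma 8, the logarithm of the number of words is $O(R^6s^8\log k)$. This proves (i) and completes the proof of Theorem 4. ∎

## 4. Colouring the labels

In both proofs below, we give the labels of Theorem 4 independent, uniformly random colours from $[r]$. For a prime $p$ with $k\le p<B$, we give $a\in\mathbb Z/p\mathbb Z$ the colour of $\Lambda(a/p)$.

Call a word $\omega(x,\delta)$ *spread* if no label occurs in it more than $s+1$ times. By Theorem 4(ii), every $k$-AP in $\mathbb Z/p\mathbb Z$ has a spread word. The same holds for every $k$-AP in the interval $[p]$, since its common difference is nonzero modulo $p$. So it suffices to control the colours on all spread words.

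**Proof of Theorem 1.** Put $Y=k\log r$, so $Y\ge k$. Let $s=2^\tau$ be the largest power of two not exceeding $k^{1/20}$. Let $R$ be the largest multiple of 4 not exceeding $Y^{1/12}$. Once $k$ exceeds an absolute constant, we have
$$R\ge Y^{1/13}\ge32,\qquad 2\tau+1\ge\frac{\log k}{11},$$
and hence $\log B\ge Y^{(\log k)/143}$.

Put $N_*=2^{Y^{(\log k)/150}}$. For large $k$ we have $k\le N_*$ and $2N_*<B$. By Bertrand's postulate, there is a prime $p$ with $N_*<p<B$.

Since $\log r\ge1$,
$$R^6s^8\le(k\log r)^{1/2}k^{2/5}\le k^{9/10}\log r.$$
So there are at most $r^{Ak^{9/10}\log k}$ words. Each spread word contains at least $k/(s+1)\ge k^{19/20}/2$ distinct labels. The probability that some spread word is monochromatic is therefore at most
$$r^{\,Ak^{9/10}\log k+1-k^{19/20}/2}.$$
The exponent is negative once $k$ exceeds an absolute constant. Hence some $r$-colouring of $[p]$ has no monochromatic $k$-AP, and $W(k;r)>p>N_*$. ∎

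**Proof of Theorem 2.** Let $s$ be the largest power of two not exceeding $k^{\eta/20}$. Let $R$ be the largest multiple of 4 not exceeding $k^{\eta/12}$. As above, for large $k$ we have $R\ge32$ and $\log B\ge k^{\eta^2(\log k)/143}$, so $2N<B$. Choose a prime $p$ with $N\le p\le2N$, taking $p=N$ if $N$ is prime. There are at most $2^{Ak^{9\eta/10}\log k}$ words.

We use Chernoff's inequality in the following form. If $Z$ is a sum of independent random variables with values in $[0,b]$, and $0<\gamma\le1$, then
$$\mathbb P\big(|Z-\mathbb EZ|\ge\gamma\,\mathbb EZ\big)\le2\exp\Big(-\frac{\gamma^2\,\mathbb EZ}{3b}\Big).$$

Fix a spread word and a colour, and let $Z$ count the positions receiving that colour. Grouping positions by their labels writes $Z$ as a sum of independent variables in $[0,s+1]$, with $\mathbb EZ=k/r$. Take $\gamma=\sqrt{rk^{\eta-1}}\le1$. Then
$$\mathbb P\Big(|Z-k/r|\ge\sqrt{k^{1+\eta}/r}\Big)\le2\exp\Big(-\frac{k^\eta}{3(s+1)}\Big)\le2\exp\big(-k^{19\eta/20}/6\big).$$
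The probability of such a deviation for some spread word and some colour is at most
$$2k\cdot2^{Ak^{9\eta/10}\log k}\exp\big(-k^{19\eta/20}/6\big),$$
which is less than 1 for large $k$. This gives the required colouring. Since $\sqrt{k^{1+\eta}/r}\le k/r$, every colour occurs on every $k$-AP. ∎

**Proof of Corollary 3.** (a) For $N\ge2$, put
$$\kappa(N)=\max\Big\{k_0,\ \big\lceil2^{\sqrt{150\log\log N}}\big\rceil\Big\}.$$
Theorem 1 gives $W(\kappa(N);2)>N$. For each $i\ge0$, two-colour the integers in the block $[2^i,2^{i+1})$ with no monochromatic $\kappa(2^{i+1})$-AP.

Consider a monochromatic progression in $[N]$ with $\ell$ terms and largest term $x$. Its largest $\lceil\ell/2\rceil$ terms lie in $[x/2,x]$, which meets at most two blocks. So at least $\ell/4$ consecutive terms lie in a single block. Hence, for large $N$,
$$\ell<4\kappa(2N)\le2^{13\sqrt{\log\log N}}.$$

(b) Apply Theorem 2 with $r=\lfloor k^{1-\eta}\rfloor$ and delete the smallest colour class. That class has at most $N/r$ elements and meets every $k$-AP.

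(c) A two-colouring has no rainbow $k$-AP when $k\ge3$. Hence $H(k)\ge W(k;2)$, and Theorem 1 applies. ∎
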